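# Amalgamated free products of hyperfinite factors remember the number of factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M_k$ be the free product of $k$ copies of $L(\mathbb Z\wr\mathbb Z)$, amalgamated over the algebra $A$ of the acting group. Kunnawalkam Elayavalli and Patchell classified the amenable extensions of $A$ in $M_k$ and asked whether the factors $M_k$ are isomorphic. We extend their classification to arbitrary weakly mixing amalgams. We then show that $M_l$ embeds in an amplification of $M_k$ only if $l\le k$. For amalgams of at least three hyperfinite factors over a mixing masa, we describe all isomorphisms and show that the fundamental group is trivial. Finally, every masa of $M_k$ lies in at most $k$ maximal amenable subfactors up to unitary conjugacy.

## 1. Introduction

### Previous results

For $2\le k\le\infty$, let $M_k=*_A(N_i)$ be the free product of $k$ copies $N_i$ of $L(\mathbb Z\wr\mathbb Z)$ over the algebra $A=L(\mathbb Z)$ of the acting group. Kunnawalkam Elayavalli and Patchell [KEP] proved that every amenable algebra $A\subset P\subset M_k$ lies in $\bigoplus_i p_iN_ip_i$ for some partition of unity $(p_i)$ in $A$.

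Let $m(B)$ be the number of maximal amenable subalgebras that contain a masa $B$ and are factors. Their theorem gives $m(A)=k$. They raised three problems.

1. Does the theorem hold for arbitrary mixing masas in hyperfinite factors?
2. Are the $M_k$ isomorphic for different $k$? They call this a key open question.
3. Is $\theta(M_k)=\sup_B m(B)$, with the supremum over all masas, equal to $k$?

I know of no later progress on these problems. The absorption theorems that followed Popa's work [Po83] give uniqueness of amenable extensions. The most general ones relevant here are due to Boutonnet and Houdayer [BH] for amalgams, and to Ariza Mejía, Chifan, Fernández Quero and Ioana [ACFI] for hyperbolically embedded subgroups. They do not cover subalgebras of $A$, for which uniqueness fails.

The Bass–Serre rigidity theorems of [IPP, CH] require nonamenable free factors. Hayes' approach to arbitrary masas of free group factors [Hay] uses 1-bounded entropy, which vanishes for every $M_k$.

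### New results

Throughout, $M=*_A(N_i)_{i\in I}$ is a tracial amalgamated free product with separable predual, and $I$ is countable with $|I|\ge2$. Put $E=E_A$ and $N_i^\circ=N_i\cap\ker E$.

The inclusion $A\subset N_i$ is *mixing* if $\|E(xa_ny)\|_2\to0$ for all $x,y\in N_i^\circ$ and all bounded weakly null sequences $(a_n)$ in $A$. We call $M$ a *mixing masa amalgam* if each $N_i$ is a hyperfinite II$_1$ factor in which $A$ is a mixing masa. The $M_k$ are examples, because $\mathbb Z$ is malnormal in $\mathbb Z\wr\mathbb Z$.

Our first theorem solves Problem 1. It assumes neither that the $N_i$ are amenable nor that $A$ is abelian, and $P$ need not contain $A$.

**Theorem A.** *Let $p\in A$ be a projection, and let $B\subset pAp$ satisfy*

> (WM) *for each $i$ there are unitaries $u_n\in B$ with $\|E(xu_ny)\|_2\to0$ for all $x,y\in N_i^\circ$.*

*Let $B\subset P\subset pMp$, where $P$ is amenable, or merely amenable relative to $A$. Then there are projections $p_i\in P'\cap pAp$ with $\sum_ip_i=p$ and $Pp_i\subset p_iN_ip_i$.*

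The main results concern subalgebras whose position is not known in advance. The symbol $\prec$ denotes Popa's intertwining relation.

**Theorem B.** *Assume that all $N_i$ are amenable. Let $Q=*_B(P_j)_{j\in I'}$, where $|I'|\ge3$, each $P_j$ is amenable, and $P_j\not\prec_{P_j}B$. Suppose that $Q\subset pMp$, with matching normalized traces.*

1. *We have $B\prec_MA$.*
2. *If $B$ is diffuse and all $A\subset N_i$ are mixing, then $|I'|\le|I|$.*

*In particular, for $2\le k,l\le\infty$, the factor $M_l$ embeds in some amplification of $M_k$ if and only if $l\le k$.*

Thus the $M_k$ are pairwise not stably isomorphic, which solves Problem 2. Mixing cannot be omitted in (2), since $A\bar\otimes L(\mathbb F_3)\subset A\bar\otimes L(\mathbb F_2)$.

**Theorem C.** *Let $M=*_A(N_i)_{i\in I}$ and $Q=*_B(P_j)_{j\in I'}$ be mixing masa amalgams with $\max(|I|,|I'|)\ge3$. If $\alpha:Q\to M^t$ is an isomorphism, then $t=1$, and there are a unitary $w\in M$ and a bijection $\sigma:I'\to I$ with*
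$$w\alpha(B)w^*=A,\qquad w\alpha(P_j)w^*=N_{\sigma(j)}.$$
*In particular, $M_k$ has trivial fundamental group for $3\le k\le\infty$.*

Let $\bar m(B)$ be the number of unitary conjugacy classes among the subfactors counted by $m(B)$.

**Theorem D.** *Let $M$ be a II$_1$ factor with all $N_i$ amenable, and let $B\subset M$ be any masa.*

1. *If $B\not\prec_MA$, then $\bar m(B)\le2$.*
2. *If $M$ is a mixing masa amalgam with $|I|=k$, then $\bar m(B)\le k=\bar m(A)$. Moreover, either $m(B)\le k$ or $m(B)=2^{\aleph_0}$.*

This solves Problem 3 when extensions are counted up to conjugacy, and also when the supremum is taken over finite values of $m(B)$. I do not prove the literal equality $\theta(M_k)=k$, since the value $2^{\aleph_0}$ is not excluded. Theorem C for $|I|=|I'|=2$ also remains open.

### Method

The motivation is that a group acting on a tree without bounded orbits cannot preserve three mutually singular probability measures on the boundary. Proposition 5.2 is an analogue for subalgebras.

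The use of central states follows Boutonnet–Carderi [BC], Ozawa [Oz] and [BH]. Identity (4.1) is an operator form of the free Cotlar identity of Mei and Ricard [MR, §3.1]. The algebra in Section 4 is a variant of Hasegawa's Bass–Serre tree algebra [Has]. Lemma 7.1 was suggested by the "duplicity" of boundary realizations of free group representations, studied by Kuhn and Steger (see [HKS]). No theorem from these papers is used.

## 2. Conventions and standard facts

The notation $B\subset pMp$ means that $B$ is a von Neumann subalgebra with unit $p\ne0$. Put $H=L^2(M)$. Let $\lambda$ and $\rho$ denote left and right multiplication on $H$, and let $Jx=x^*$.

A *reduced word* is a product $x_1\cdots x_n$ with $n\ge1$, $x_r\in N_{i_r}^\circ$ and $i_r\ne i_{r+1}$. It *begins in* $i_1$ and *ends in* $i_n$. The span $\mathcal W$ of $A$ and the reduced words is a weakly dense $*$-subalgebra of $M$.

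Let $B\subset pMp$. A *$B$-hypertrace* on a C\*-algebra containing $M$ is a positive functional $\varphi$ such that $\varphi|_M=\tau(p\,\cdot)$ and $\varphi(bT)=\varphi(Tb)$ for all $b\in B$ and all $T$.

**(S1)** [Po06b] We have $B\not\prec_MA$ if and only if there are unitaries $u_n\in B$ with $\|E(xu_ny)\|_2\to0$ for all $x,y\in M$. If $B\prec_MA$, there are a projection $b\in B$, a normal $*$-homomorphism $\vartheta:bBb\to A$, and a nonzero partial isometry $v\in bM$ with $xv=v\vartheta(x)$ for $x\in bBb$.

**(S2)** ([Po06a, Theorem A.1], [HV, Theorem 2.5]) If $A\subset M$ and $B\subset pMp$ are masas and $B\prec_MA$, there is a nonzero partial isometry $v\in M$ with $v^*v\in B$, $vv^*\in A$ and $vBv^*=Avv^*$.

**(S3)** [Co, OP] Amenable means injective. Injectivity passes to commutants, corners, direct sums and ranges of conditional expectations. An algebra $P\subset pMp$ is amenable if and only if $\mathbb B(H)$ has a $P$-hypertrace. It is *amenable relative to $A$* if $\langle M,e_A\rangle=\rho(A)'$ has one. An amenable algebra and a unitary normalizing it generate an amenable algebra.

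**(S4)** Suppose that all $A\subset N_i$ are mixing. Let $D\subset aAa$ be diffuse and let $\vartheta:D\to A$ be a $*$-homomorphism. If $y\in aM$ satisfies $dy=y\vartheta(d)$ for all $d\in D$, then $y\in A$.

To check (S4), note that $E(x'x_r\,b\,y_1y')=E(x'E(x_rby_1)y')$ for reduced words $x'x_r$, $y_1y'$ and $b\in A$. Hence $A\subset M$ is mixing. Put $z=y-E(y)$ and take weakly null unitaries $u_n\in D$. Then
$$\|E(z^*z)\|_2=\|E(z^*z)\vartheta(u_n)\|_2=\|E(z^*u_nz)\|_2\to0.$$

By (S4), a mixing masa amalgam is a II$_1$ factor in which $A$ is a masa. We also use that $\mathbb M_n(M)=*_{\mathbb M_n(A)}\mathbb M_n(N_i)$, and that amenability and mixing pass to these amplifications.

## 3. First-letter systems and Theorem A

A *first-letter system* in a unital $*$-algebra containing $\mathcal W$ is a family $(\chi_i)_{i\in I}$ of pairwise orthogonal projections commuting with $A$, such that the projections $f_i=1-\chi_i$ satisfy
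$$f_ixf_i=E(x)f_i\qquad(x\in N_i).\tag{3.1}$$
Since $\chi_j\le f_i$ for $j\ne i$, induction on length gives
$$f_ixf_j=0\quad\text{for every reduced word $x$ beginning in $i$ and ending in $j$}.\tag{3.2}$$

The basic example is $(L_i)$, where $L_i$ projects $H$ onto the closed span of the reduced words beginning in $i$. Put $R_i=JL_iJ$. Both $L_i$ and $R_i$ preserve $\mathcal W$ and commute with $\lambda(A)$ and $\rho(A)$. For fixed $m\in I$, the family $(L_i+\delta_{im}e_A)_i$ is another first-letter system.

In the next two statements, $(\chi_i)$ is a first-letter system in a C\*-algebra containing $M$.

**Lemma 3.1.** *Let $B\subset pN_ip$, let $\varphi$ be a $B$-hypertrace, and let $x\in N_i$. Suppose that unitaries $u_n\in B$ satisfy $\|E(xbu_nx^*)\|_2\to0$ for all $b\in B$. Then $\varphi(x^*f_ix)=0$.*

*Proof.* Assume $\|x\|\le1$. Put $X=x^*f_ix$ and $X_n=u_nXu_n^*$, so that $\varphi(X_n)=\varphi(X)$. By (3.1),
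$$X_mX_n=u_mx^*f_i\,E(xu_m^*u_nx^*)\,xu_n^*.$$
Cauchy–Schwarz gives $|\varphi(X_mX_n)|\le\|E(xu_m^*u_nx^*)\|_2$. Given $\varepsilon>0$, pass to a subsequence for which this is at most $\varepsilon$ whenever $m<n$. Then
$$\varphi(X)^2\le\varphi\Big(\big(\tfrac1n\textstyle\sum_{m\le n}X_m\big)^2\Big)\le\tfrac1n+\varepsilon$$
for every $n$. ∎

**Proposition 3.2.** *Let $B\subset pAp$ satisfy (WM), and let $\varphi$ be a $B$-hypertrace with GNS vector $\xi$.*

(a) *If $x$ is a reduced word beginning in $i$, then $x\xi$ and all $x\chi_m\xi$ lie in the range of $\chi_i$.*

(b) *There are positive $h_i\in pAp$ with $\sum_ih_i\le p$ such that $\varphi(\chi_ix)=\varphi(x\chi_i)=\tau(h_ix)$ for all $x\in M$.*

*Proof.* Let $x\in N_i^\circ$. Lemma 3.1 gives $f_ix\xi=0$. By (3.1), $f_ix\chi_m=0$ for $m\ne i$, and $f_ix\chi_i\xi=f_ix\xi=0$. This proves (a) for words of length one, and (3.2) gives the general case.

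By (a), we have $\chi_ix\xi=(L_ix)\xi$ for $x\in\mathcal W\cap\ker E$, so $\varphi(\chi_ix)=0$. By $\|\cdot\|_2$-continuity and taking adjoints, $\varphi(\chi_ix)=\varphi(x\chi_i)=0$ on all of $\ker E$. On $A$, the functionals $\varphi(\chi_i\,\cdot)$ are positive with sum at most $\tau(p\,\cdot)$. Let $h_i$ be their densities. ∎

**Proof of Theorem A.** Take a $P$-hypertrace $\varphi$ on $\langle M,e_A\rangle$, and apply Proposition 3.2 with $\chi_i=L_i$. Fix $y\in P$ and put $y^\circ=y-E(y)$.

Let $x\in N_i^\circ$, and let $w$ be a reduced word beginning in $j\ne i$. Since $w\xi=\chi_jw\xi$ and $\chi_jx\xi=0$,
$$\tau(w^*xy)=\varphi(w^*\chi_jxy)=\varphi(yw^*\chi_jx)=0.$$
So $y$ is orthogonal to all reduced words of length at least two. In particular, $L_iy=E_{N_i}(y^\circ)$.

For $x\in M$, centrality gives $\varphi(x^*\chi_iy)=\varphi(yx^*\chi_i)=\tau(x^*h_iy)$. Splitting $y=y^\circ+E(y)$ and using Proposition 3.2 instead gives
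$$\varphi(x^*\chi_iy)=\tau(x^*L_iy)+\tau(x^*E(y)h_i).$$
Hence $h_iE(y)=E(y)h_i$ and $h_iy^\circ=E_{N_i}(y^\circ)$. Applying the last identity to $y^*$ gives $y^\circ h_i=E_{N_i}(y^\circ)$. Therefore $h_i\in P'$.

We also have $h_i^2y^\circ=E_{N_i}(h_iy^\circ)=h_iy^\circ$. So the spectral projection $p_i=1_{\{1\}}(h_i)\in P'\cap pAp$ satisfies $p_iy^\circ=E_{N_i}(y^\circ)$, and $Pp_i\subset N_i$. The $p_i$ are pairwise orthogonal because $\sum h_i\le p$.

The remaining projection $r=p-\sum p_i$ satisfies $ry^\circ=0$, so $Pr\subset A$. Add $r$ to any one of the $p_i$. ∎

**Corollary 3.3.** *In a mixing masa amalgam, the maximal amenable subalgebras having diffuse intersection with $A$ are exactly the algebras $\bigoplus_ip_iN_ip_i$, where $(p_i)$ is a partition of unity in $A$. In particular, $m(A)=|I|$.*

*Proof.* Every diffuse subalgebra of $A$ satisfies (WM), and the listed algebras are amenable. By Theorem A, it remains to see that they are pairwise incomparable. Suppose $\bigoplus p_iN_ip_i\subset\bigoplus q_iN_iq_i$, and put $r=p_iq_j$ with $i\ne j$. Then $rN_ir\subset N_i\cap N_j=A$, which forces $r=0$. Hence $p_i=q_i$ for all $i$. ∎

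## 4. An injective algebra containing $M$

Every first-letter system satisfies
$$\chi_ix\chi_j=(L_ix)\chi_j+\chi_i(R_jx)-L_iR_jx+\delta_{ij}\chi_iE(x)\qquad(x\in\mathcal W).\tag{4.1}$$
This is clear for $x\in A$. For a reduced word beginning in $i'$ and ending in $j'$, it says that $(\chi_i-\delta_{ii'})x(\chi_j-\delta_{jj'})=0$. That follows from (3.2), because $\chi_i-\delta_{ii'}=(\chi_i-\delta_{ii'})f_{i'}$.

Let $\mathcal D$ be the universal unital C\*-algebra generated by the $*$-algebra $\mathcal W$ and a first-letter system. It exists because $\mathcal W$ is spanned by unitaries. By (4.1),
$$\mathcal D_0=\mathcal W+\sum_i\operatorname{span}\mathcal W\chi_i\mathcal W$$
is a dense $*$-subalgebra. The examples in Section 3 give representations $\pi$ and $\pi_m$ ($m\in I$) of $\mathcal D$ on $H$, which extend $\lambda$ and satisfy
$$\pi(\chi_i)=L_i,\qquad\pi_m(\chi_i)=L_i+\delta_{im}e_A.$$

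Call a representation of $\mathcal D$ *normal* if its restriction to $\mathcal W$ extends to a normal representation of $M$. Call a vector $\eta$ *$C$-bounded* if $\|x\eta\|\le C\|x\|_2$ for all $x\in\mathcal W$.

Let $\mathcal N$ be the weak closure of $\mathcal D$ in the direct sum of all its normal GNS representations. Then $\mathcal N$ contains $M$ and is a direct summand of $\mathcal D^{**}$. Every normal representation of $\mathcal D$ extends normally to $\mathcal N$.

For $B\subset pMp$, let $\mathcal S(B)$ be the set of **normal $B$-hypertraces on $\mathcal N$**. The support of $\varphi\in\mathcal S(B)$ lies under $p$ and commutes with $B$. If $\xi$ is its GNS vector, the formula $(T\xi)b=Tb\xi$ defines a right action of $B$ commuting with $\mathcal N$. Unitaries of $B$ act as unitaries.

**Lemma 4.1.** *If $P\subset pMp$ is amenable, then $\mathcal S(P)\neq\emptyset$. If $I$ is finite, there is $\varphi\in\mathcal S(P)$ with $\varphi(1-\sum_i\chi_i)=0$.*

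*Proof.* Take a $P$-hypertrace $\psi$ on $\mathbb B(H)$, fix $m\in I$, and put $\varphi=\psi\circ\pi_m$. Let $\xi$ be the GNS vector of $\varphi$.

For $b\in\mathcal W$, the vector $\eta=b\xi$ is bounded. By (4.1), there is a constant $C$ with $|\langle x\chi_i\eta,\chi_i\eta\rangle|\le C\|x\|_2$ for all $x\in\mathcal W$. Thus the vector functionals of $\eta$ and $\chi_i\eta$ on $\mathcal W$ extend to normal positive functionals on $M$. The cyclic $\mathcal W$-subspaces of these vectors span $\mathcal D_0\xi$. So the GNS representation is normal, and $\varphi$ extends normally to $\mathcal N$, with $\varphi|_M=\tau(p\,\cdot)$.

For $T\in\mathcal D$ and $y\in M$ we have $\varphi(Ty)=\psi(\pi_m(T)y)$ and $\varphi(yT)=\psi(y\pi_m(T))$. Indeed, these identities hold for $y\in\mathcal W$, and all four expressions are $\|\cdot\|_2$-continuous in $y$. Hence $\varphi\in\mathcal S(P)$. For finite $I$, note that $\sum_i\pi_m(\chi_i)=1$. ∎

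**Lemma 4.2.** *If all $N_i$ are amenable, then $\mathcal N$ is injective.*

*Proof.* Let $\mathcal N$ act on $\mathcal H$. Let $g_i\ge f_i$ be the projection onto $\overline{\operatorname{span}}\,N_if_i\mathcal H$. It commutes with $N_i$. Put $z_i=1-g_i$, $d_i=g_i-f_i$ and $e=1-\sum_i\chi_i$. Then $\chi_i=z_i+d_i$, and
$$\mathcal R=Ae\oplus\bigoplus_i(N_iz_i\oplus Ad_i)$$
is an injective subalgebra of $\mathcal N$ containing $A$ and all $\chi_i$. So $\mathcal R'$ is injective.

By (3.1), $g_i\mathcal H\cong L^2(N_i)\otimes_Af_i\mathcal H$. For $X\in\mathcal R'$, define $\Lambda_i(X)=1\otimes Xf_i$ on this space. Explicitly, $\Lambda_i(X)y\eta=yX\eta$ for $y\in N_i$ and $\eta\in f_i\mathcal H$. This operator commutes with $N_i$ and $f_i$, and agrees with $X$ on $f_i\mathcal H$. Thus
$$\Lambda(X)=Xe+\sum_i\big(Xz_i+\Lambda_i(X)d_i\big)$$
is a normal unital $*$-endomorphism of $\mathcal R'$.

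We have $\Lambda(X)=X$ exactly when $Xg_i=\Lambda_i(X)$ for all $i$. Since $Xz_i$ already commutes with $N_i$, this holds exactly when $X$ commutes with every $N_i$. So the fixed point algebra of $\Lambda$ is $\mathcal N'$.

As $\Lambda$ is normal, any point-ultraweak cluster point of its Cesàro means is a conditional expectation $\mathcal R'\to\mathcal N'$. Hence $\mathcal N'$ and $\mathcal N$ are injective. ∎

## 5. The two-ends principle

Fix a free ultrafilter $\omega$ on $\mathbb N$. In the Hilbert space ultrapower $H^\omega$, put
$$\mathcal K=\{(\eta_n):\ \lim_\omega\|e_A(a\eta_nb)\|_2=0\text{ for all }a,b\in\mathcal W\}.$$
This closed subspace is invariant under $\lambda(\mathcal W)$, $\rho(\mathcal W)$ and $J$. By (S1), if $B\not\prec_MA$, then some sequence of unitaries of $B$ defines a nonzero vector of $\mathcal K$.

The projection $L_i+\delta_{ij}e_A$ commutes with $\rho(N_j)$. Hence $[L_i,\rho(b)]$ vanishes on $\mathcal K$ for $b\in N_j$, and then for all $b\in\mathcal W$ by the Leibniz rule. Together with $e_A\lambda(a)L_i=e_A\lambda(R_ia)$, this shows that $L_i\mathcal K\subset\mathcal K$. The symmetric statements hold for $R_j$, and $[L_i,R_j]=0$.

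For $S,T\in\mathcal D$ and $x\in H$, write
$$S\cdot x=\pi(S)x,\qquad x\cdot T=J\pi(T^*)Jx,\qquad S\cdot x\cdot T=S\cdot(x\cdot T).$$
We have shown that these left and right actions preserve $\mathcal K$ and commute on it. They therefore extend to commuting normal actions of $\mathcal D^{**}$ on $\mathcal K$. Note also that the actions of $\mathcal D_0$ on $H$ preserve $\mathcal W$.

**Lemma 5.1.** *Let $x_n\in\mathcal W$ be contractions of $M$ with $(x_n)\in\mathcal K$. In a normal representation of $\mathcal D$, let $\xi$ be a bounded vector and let $\eta_n$ be $C$-bounded vectors. Then, for $S,T\in\mathcal D_0$,*
$$\lim_\omega\big|\big\langle(S\cdot x_n\cdot T)\xi-S(x_n\cdot T)\xi,\ \eta_n\big\rangle\big|\le2C\|S\|\,\|T\xi\|.$$

*Proof.* Write $\approx$ for equality modulo finite sums of sequences $r_nU$ and $Ur_n$, where $U\in\mathcal D_0$ is fixed, $r_n\in\mathcal W$, and $\lim_\omega\|r_n\|_2=0$. We claim that
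$$Sx_nT\approx(S\cdot x_n)T+S(x_n\cdot T)-S\cdot x_n\cdot T.\tag{5.1}$$

If $S\in\mathcal W$, this is an equality. If $T\in\mathcal W$, it follows from the commutation of the two actions on $\mathcal K$. By bilinearity, it remains to treat $S=a\chi_ib$ and $T=c\chi_jd$ with $a,b,c,d\in\mathcal W$. With $y_n=bx_nc$, identity (4.1) gives
$$Sx_nT=a(L_iy_n)\chi_jd+a\chi_i(R_jy_n)d-a(L_iR_jy_n)d+\delta_{ij}a\chi_iE(y_n)d.$$
Up to errors tending to zero in $\|\cdot\|_2$, the commutation on $\mathcal K$ gives
$$aL_iy_n=(S\cdot x_n)c,\qquad(R_jy_n)d=b(x_n\cdot T),\qquad a(L_iR_jy_n)d=S\cdot x_n\cdot T.$$
Also $\lim_\omega\|E(y_n)\|_2=0$. This proves (5.1).

Apply (5.1) to $\xi$ and pair with $\eta_n$. The error terms vanish in the limit, because $r_n\xi\to0$ and $r_n^*\eta_n\to0$. Finally, both $|\langle Sx_nT\xi,\eta_n\rangle|$ and $|\langle T\xi,(S\cdot x_n)^*\eta_n\rangle|$ are at most $C\|S\|\|T\xi\|$. The second bound uses only $\|S\cdot x_n\|_2\le\|S\|$. ∎

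The bound does not depend on the lengths of the words in $S$ and $T$. This lets us pass to the bidual.

**Proposition 5.2.** *Let $B\subset pMp$, and let $u=(u_n)\in H^\omega$ be given by unitaries of $B$. Assume that the orthogonal projection $x$ of $u$ onto $\mathcal K$ is represented by contractions of $M$. Then*
$$(1-s)\cdot x\cdot(1-s)=0$$
*for the support $s\in\mathcal D^{**}$ of every $\varphi\in\mathcal S(B)$. Consequently:*

(a) *If two elements of $\mathcal S(B)$ have orthogonal supports $s_1,s_2$, then $x=s_1\cdot x\cdot s_2+s_2\cdot x\cdot s_1$.*

(b) *If three elements of $\mathcal S(B)$ have pairwise orthogonal supports, then $x=0$.*

*Proof.* By Kaplansky's theorem, represent $x$ by contractions $x_n\in\mathcal W$. Let $\xi$ be the GNS vector of $\varphi$. The vectors $\xi$ and $\eta_n=u_n\xi$ are $1$-bounded.

Let $T\in\mathcal D_0$ be a self-adjoint contraction. Centrality gives $\|T\eta_n\|=\|T\xi\|$, so $|\langle T(x_n\cdot T)\xi,\eta_n\rangle|\le\|T\xi\|$. Also $\langle y\xi,\eta_n\rangle=\tau(u_n^*y)$ for $y\in M$. Lemma 5.1 with $S=T$ yields
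$$|\langle T\cdot x\cdot T,x\rangle|=|\langle T\cdot x\cdot T,u\rangle|\le3\|T\xi\|.$$
By Kaplansky's theorem, we can let $T\to1-s$ strongly in $\mathcal D^{**}$. The right side tends to $0$, and the left side tends to $\|(1-s)\cdot x\cdot(1-s)\|^2$.

Given orthogonal supports $s_1,\dots,s_n$, put $s_0=1-\sum_js_j$ and expand $x=\sum_{a,b}s_a\cdot x\cdot s_b$. A term vanishes unless $\{a,b\}\supset\{1,\dots,n\}$. This gives (a) and (b). ∎

**Corollary 5.3.** *Suppose that three elements of $\mathcal S(B)$ have pairwise orthogonal supports. Then $B\prec_MA$. If $B$ is abelian, there are countably many partial isometries $v_r\in M$ and normal $*$-homomorphisms $\vartheta_r:B\to A$ such that*
$$\sum_rv_rv_r^*=p,\qquad bv_r=v_r\vartheta_r(b)\quad(b\in B).$$

*Proof.* The first assertion follows from (S1) and Proposition 5.2(b).

For the second, take a maximal family of pairs $(v_r,\vartheta_r)$ satisfying the intertwining relation, with nonzero pairwise orthogonal projections $v_rv_r^*\le p$. The projection $z=p-\sum v_rv_r^*$ commutes with $B$.

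Suppose $z\ne0$. By maximality and (S1), $Bz\not\prec_MA$. Unitaries of $Bz$ lift to $B$, so there are unitaries $u_n\in B$ with $(u_nz)\in\mathcal K$. On the other hand,
$$u_n(p-z)=\sum_rv_r\vartheta_r(u_n)v_r^*.$$
This is approximated in $\|\cdot\|_2$, uniformly in $n$, by finite sums $\sum a_r\vartheta_r(u_n)a_r^*$ with $a_r\in\mathcal W$. Such sequences are orthogonal to $\mathcal K$. Thus the projection of $(u_n)$ onto $\mathcal K$ is $(u_nz)\neq0$, contradicting Proposition 5.2(b). ∎

## 6. Embeddings and isomorphisms

From now on all $N_i$ are amenable, so $\mathcal N$ is injective.

**Lemma 6.1.** *In the setting of Theorem B, any functionals $\varphi_j\in\mathcal S(P_j)$ have pairwise orthogonal supports $s_j$.*

*Proof.* By injectivity, the inclusion $Q\subset p\mathcal Np$ extends to a unital completely positive map $\Psi:\mathbb B(L^2Q)\to p\mathcal Np$. This map is $Q$-bimodular, so $\tau(p)^{-1}\varphi_j\circ\Psi$ is a $P_j$-hypertrace for $Q$.

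Let $L_j^Q$ be the first-letter projections of $Q$, and put $T_j=\Psi(L_j^Q)$. Since $P_j\not\prec_{P_j}B$, Lemma 3.1 applies in $Q$ to the algebra $P_j$ and $x=1$. It gives $\varphi_j(p-T_j)=0$. Thus $T_js_j=s_j$, and so $s_j\le T_j$. Since $\sum_jT_j\le p$, the $s_j$ are pairwise orthogonal. ∎

**Lemma 6.2.** *Let $I$ be finite, and let $D\subset aAa$ satisfy (WM). If $\psi\in\mathcal S(D)$ and $\psi(1-\sum_i\chi_i)=0$, then*
$$\psi\le\Omega_a:=\sum_{m\in I}\langle\pi_m(\,\cdot\,)a,a\rangle\quad\text{on }\mathcal N.$$

*Proof.* Let $\xi$ and $h_m\le a$ be as in Proposition 3.2. By part (a) of that proposition, the map $x\mapsto x\chi_m\xi$ on $\mathcal W$ intertwines $\pi_m(\chi_i)$ with $\chi_i$. So for $T\in\mathcal D_0$ we have $T\chi_m\xi=t_m\chi_m\xi$, where $t_m=\pi_m(T)1\in\mathcal W$. Since $\xi=\sum_m\chi_m\xi$, part (b) gives
$$\psi(T)=\sum_m\tau(t_mh_m)=\sum_m\langle\pi_m(T)\rho(h_m)1,1\rangle.$$
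This identity extends to $\mathcal N$ by normality. The operators $0\le\rho(h_m)\le\rho(a)$ commute with $\pi_m(\mathcal N)$, which gives the inequality. ∎

**Proof of Theorem B.** We have $\mathcal S(P_j)\subset\mathcal S(B)$. Part (1) follows from Lemmas 4.1 and 6.1 and Corollary 5.3.

For (2), we may assume that $k=|I|$ is finite. Fix $l\ge3$ distinct indices $1,\dots,l$ in $I'$, and fix $0<\varepsilon<1$. We must show that $l\le k$.

Choose a diffuse abelian subalgebra $D\subset B$, and apply Corollary 5.3 to $D$. Each $v_r^*v_r$ lies under $\vartheta_r(p)$ and commutes with the diffuse algebra $\vartheta_r(D)$. So it belongs to $A$ by (S4). Choose $n$ with
$$\tau\Big(p-\sum_{r\le n}v_rv_r^*\Big)\le\varepsilon^2\tau(p).$$

Let $v\in\mathbb M_n(M)$ have first row $(v_1,\dots,v_n)$ and all other rows zero. It is a partial isometry with $v^*(D\otimes e_{11})v\subset\mathbb M_n(A)$. Extend $v$ to a unitary $w$. Replace $M$ by $\mathbb M_n(M)$ and $Q$ by $w^*(Q\otimes e_{11})w$. In the new notation, $a=v^*v$ is a projection satisfying
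$$a\in A\cap D',\qquad a\le p,\qquad Da\subset aAa,\qquad\tau(p-a)\le\varepsilon^2\tau(p).$$

Now work with the algebra $\mathcal N$ of this amplified amalgam. By Lemma 4.1, choose $\varphi_j\in\mathcal S(P_j)$ vanishing on $1-\sum\chi_i$. Let $s_j$ and $\xi_j$ be their supports and GNS vectors.

The functionals $\psi_j=\varphi_j(a\cdot a)$ belong to $\mathcal S(Da)$. They vanish on $1-\sum\chi_i$, since $a$ commutes with each $\chi_i$. As $Da$ is diffuse, it satisfies (WM), and Lemma 6.2 gives $\psi_j\le\Omega_a$. Furthermore,
$$\psi_j(s_j)^{1/2}=\|s_ja\xi_j\|\ge\|\xi_j\|-\|(p-a)\xi_j\|\ge(1-\varepsilon)\tau(p)^{1/2}.$$
The $s_j$ are orthogonal by Lemma 6.1, so
$$l(1-\varepsilon)^2\tau(p)\le\sum_j\Omega_a(s_j)\le\Omega_a(1)=k\tau(a)\le k\tau(p).$$
Letting $\varepsilon\to0$ gives $l\le k$.

For the last assertion, apply (2) to $\mathbb M_n(M_k)$. The case $l=2$ is trivial, and $M_l\subset M_k$ whenever $l\le k$. ∎

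**Proof of Theorem C.** Each $P_j$ is of type II$_1$ and $B$ is abelian, so $P_j\not\prec_{P_j}B$. The same holds for $A\subset N_i$. Theorem B, applied in both directions, gives $|I|=|I'|\ge3$. By symmetry we may assume that $t\le1$, and we identify $Q=pMp$.

*Step 1: conjugating $B$ onto a corner of $A$.* Choose $\varphi_j\in\mathcal S(P_j)$. For every nonzero projection $b\in B$, the functionals $\varphi_j(b\,\cdot)\in\mathcal S(Bb)$ have orthogonal supports. Thus $Bb\prec_MA$. By (S2) and maximality, there are partial isometries $v_r$ with
$$v_r^*v_r\in B,\qquad\sum_rv_r^*v_r=p,\qquad v_rv_r^*\in A,\qquad v_rBv_r^*=Av_rv_r^*.$$
For $r\ne r'$, the partial isometry $v_r^*v_{r'}\in Q$ conjugates a corner of $B$ onto an orthogonal corner of $B$. By (S4) applied in $Q$, it lies in $B$, so it is zero. Hence $\sum_rv_r$ is a partial isometry. After conjugating by it, we may assume that $p\in A$ and $B=Ap$.

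*Step 2: matching the factors.* Apply Theorem A in $M$ to $P_j$. The resulting projections are central in the factor $P_j$, so $P_j\subset pN_{\sigma(j)}p$ for some $\sigma(j)$. Likewise, Theorem A in $Q$ gives $pN_ip\subset P_{\sigma'(i)}$. Distinct free factors intersect in the amalgamated subalgebra. So $\sigma$ and $\sigma'$ are mutually inverse, and $P_j=pN_{\sigma(j)}p$.

*Step 3: $p=1$.* Otherwise, choose a nonzero projection $r\in A(1-p)$ with $\tau(r)\le\tau(p)$, and fix distinct $i,i'\in I$. Take partial isometries $x\in pN_ir$ and $y\in rN_{i'}p$ with $x^*x=r=yy^*$. As $A$ is abelian, $E$ vanishes on $pMr$ and $rMp$. Thus $xy$ is a nonzero reduced word in $pMp$.

For $x'\in pN_i^\circ p$ and $y'\in pN_{i'}^\circ p$, we have
$$\langle xy,x'y'\rangle=\tau\big(y'^*E(x'^*x)y\big)=0.$$
The word $xy$ is also orthogonal to $A$ and to all reduced words with a different sequence of indices. So it is orthogonal to the algebra generated by the corners $pN_mp$, $m\in I$. By Step 2 this algebra is $Q=pMp$, a contradiction. ∎

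## 7. Extensions of an arbitrary masa

**Lemma 7.1.** *Let $B\subset pMp$ be a masa with $B\not\prec_MA$. Suppose that $\psi_1,\psi_2\in\mathcal S(B)$ have orthogonal supports $s_1,s_2$. Let $(\mathcal H,\xi)$ be the GNS space of $\psi_1$.*

(a) *We have $\mathcal H=\overline{M\xi}\cong L^2(M)p$.*

(b) *The commutant of $\mathcal N$ on $\mathcal H$ is $\rho(Q_1)$ for an amenable $Q_1\subset pMp$. This algebra contains every $P\subset pMp$ for which $\psi_1\in\mathcal S(P)$.*

(c) *The projection $s_1$ is finite in $\mathcal N$.*

*Proof.* (a) We first show that $\mathcal H_0=\{\zeta:\mathcal N\zeta\subset\overline{M\xi}\}$ is nonzero.

Choose unitaries $u_n\in B$ with $u=(u_n)\in\mathcal K$. By Proposition 5.2(a), after replacing $u_n$ by $u_n^*$ if necessary, we have $u\cdot(1-s_1)\ne0$. Take contractions $x_n\in\mathcal W$ with $\|x_n-u_n\|_2\to0$. For a self-adjoint contraction $T\in\mathcal D_0$, define the weak limit
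$$\zeta_T=\lim_\omega\,(x_n\cdot T)u_n^*\xi\in\overline{M\xi}.$$
Then $\|\zeta_T\|\le1$ and $\langle\zeta_T,\xi\rangle=\langle u\cdot T,u\rangle$.

Let $\eta\perp M\xi$ be $C$-bounded. The vectors $\eta_n=\eta u_n$, defined by the right action of $B$, are also $C$-bounded and orthogonal to $M\xi$. Lemma 5.1 therefore gives
$$|\langle S\zeta_T,\eta\rangle|\le2C\|S\|\|T\xi\|\qquad(S\in\mathcal D_0).$$
Let $T\to1-s_1$ strongly, and let $\zeta$ be a weak cluster point of $\zeta_T$. Then $\langle\zeta,\xi\rangle=\|u\cdot(1-s_1)\|^2>0$, and $\mathcal D_0\zeta\perp\eta$ for every such $\eta$. Bounded vectors are dense in the normal $M$-module $(M\xi)^\perp$. Hence $0\ne\zeta\in\mathcal H_0$.

The space $\mathcal H_0$ is an $M$-$B$-subbimodule of $L^2(M)p$. As $B$ is a masa, $\mathcal H_0=\overline{Mb\xi}$ for a projection $b\in B$. If $b\ne p$, apply the preceding argument to $B(p-b)$ and the functionals $\psi_j((p-b)\,\cdot)$. It produces a nonzero vector of $\mathcal H_0$ inside $\overline{M(p-b)\xi}$, which is impossible. So $\xi\in\mathcal H_0$, proving (a).

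(b) The commutant of $\mathcal N$ is injective. By (a), it lies in the commutant $\rho(pMp)$ of $M$. If $\psi_1\in\mathcal S(P)$, it contains the right action of $P$.

(c) The vector $\xi$ is cyclic and separating for $s_1\mathcal Ns_1$ on $s_1\mathcal H$. So this algebra is anti-isomorphic to its commutant, which is finite by (b). ∎

We need two elementary facts about II$_1$ subfactors $P,\tilde P$ of a II$_1$ factor $M$.

**(F1)** *If $P$ is maximal amenable in $M$, then $ePe$ is maximal amenable in $eMe$ for every nonzero projection $e\in P$.* Indeed, let $ePe\subset Q\subset eMe$ be amenable. Then $e(P\vee Q)e=Q$, and $e$ has central support one in $P\vee Q$. So $P\vee Q$ is amenable and equals $P$.

**(F2)** *If a nonzero partial isometry $v\in M$ conjugates a corner of $P$ onto a corner of $\tilde P$, then $P$ and $\tilde P$ are unitarily conjugate.* Indeed, cut $v$ down so that $\tau(v^*v)=1/n$. Extend $v^*v$ and $vv^*$ to unital systems of matrix units $(e_{ab})$ in $P$ and $(\tilde e_{ab})$ in $\tilde P$. Then $\sum_a\tilde e_{a1}ve_{1a}$ is the required unitary.

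**Proof of Theorem D(1).** Let $P_1,P_2,P_3\supset B$ be maximal amenable subalgebras that are factors. We show that two of them are unitarily conjugate.

Choose $\varphi_j\in\mathcal S(P_j)$ with supports $s_j$. Put
$$\varphi=\sum_j\varphi_j,\qquad q=\bigvee_js_j,\qquad\mathcal C=(Bq)'\cap q\mathcal Nq.$$
Then $s_j\in\mathcal C$, and $Bq$ is central in $\mathcal C$. For a projection $r\in\mathcal C$, let $c(r)$ be the least projection of $B$ dominating $r$. Note that $Bb\not\prec_MA$ for every nonzero projection $b\in B$.

*Step 1: if $0\ne b\le c(r)$ is a projection in $B$, then $rb$ is the support of an element of $\mathcal S(Bb)$.*

The functional $\varphi(r\cdot r)$ is $B$-central and has support $r$. Since $B$ is a masa, its density $h$ on $M$ lies in $L^1(B)$, with support $c(r)$. Put $e_n=1_{[2^n,2^{n+1})}(h)$. The required functional is the norm-convergent sum
$$X\mapsto\sum_{n\in\mathbb Z}\varphi(h^{-1}e_nb\,rXr).$$

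Proposition 5.2(b) now gives
$$c(r)c(r')c(r'')=0\quad\text{for pairwise orthogonal projections }r,r',r''\in\mathcal C.\tag{7.1}$$

*Step 2: $\mathcal C$ is abelian.*

Otherwise it contains a possibly nonunital copy of $\mathbb M_2(\mathbb C)$. All minimal projections $r$ of this copy have the same $c(r)=b$. Take a nonzero $u\in\mathcal K$ given by unitaries of $Bb$. Step 1 and Proposition 5.2(a) give $\sigma_a\cdot u\cdot\sigma_a=-u$ for each of the three Pauli matrices $\sigma_a$. But then
$$\sigma_3\cdot u\cdot\sigma_3=(\sigma_1\sigma_2)\cdot u\cdot(\sigma_2\sigma_1)=u,$$
a contradiction.

*Step 3: the case $\mathcal C=Bq$.*

Let $X\in\mathcal N$. By the Markov–Kakutani theorem, the ultraweakly closed convex hull of $\{wqXqw^*:w\in\mathcal U(B)\}$ contains an element $bq$ of $\mathcal C$. Then $\varphi_j(X)=\tau(b)$ for all $j$. Thus $\varphi_1=\varphi_2$ is a $(P_1\vee P_2)$-hypertrace.

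Compose it with a unital completely positive map $\mathbb B(H)\to\mathcal N$ extending the identity of $M$. By (S3), $P_1\vee P_2$ is amenable, so $P_1=P_2$.

*Step 4: the case $\mathcal C\ne Bq$.*

Take a projection $r\in\mathcal C\setminus Bq$. Then $p=c(r)c(q-r)\ne0$. Put $r_1=rp$ and $r_2=(q-r)p$, so that $c(r_1)=c(r_2)=p$. By (7.1), every projection $r'\le r_a$ in $\mathcal C$ equals $c(r')r_a$. Hence $\mathcal Cp=Br_1\oplus Br_2$. After cutting $p,r_1,r_2$ by a suitable nonzero projection of $Bp$, we may assume that
$$s_jp\in\{r_1,\ r_2,\ r_1+r_2\}\qquad(j=1,2,3).$$
These three projections are finite, by Step 1 and Lemma 7.1(c).

Suppose first that $s_ip=s_jp=:f$ for some $i\ne j$. Then $f$ commutes with $Q=pP_ip\vee pP_jp$. The map $x\mapsto xf$ is injective on $Q$, since $\varphi_i(x^*xf)=\tau(x^*x)$. So $Q$ embeds in the finite injective algebra $f\mathcal Nf$, and is amenable. By (F1), $pP_ip=pP_jp$. By (F2), $P_i$ and $P_j$ are conjugate.

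Otherwise, relabel so that $s_1p=r_1$, $s_2p=r_2$ and $s_3p=r_1+r_2$. Let $z$ be the central support of $r_1$ in $\mathcal N$.

If $zr_2=0$, replace $\varphi_3$ by $\varphi_3(z\,\cdot)/\varphi_3(z)$. This functional belongs to $\mathcal S(P_3)$, because its density on $M$ lies in $P_3'\cap M=\mathbb C$. Its support $s_3z$ satisfies $s_3zp=r_1=s_1p$. The argument for equal supports shows that $P_1$ and $P_3$ are conjugate.

If $zr_2\ne0$, the GNS representations of $\varphi_1(p\,\cdot)$ and $\varphi_2(p\,\cdot)$ are not disjoint. By Lemma 7.1 and (F1), both act on $L^2(M)p$, with commutants $\rho(pP_1p)$ and $\rho(pP_2p)$. A nonzero partial isometry intertwining them conjugates a corner of the first commutant onto a corner of the second. It commutes with $M$, so it equals $\rho(v)$ for some $v\in pMp$. By (F2), $P_1$ and $P_2$ are conjugate. ∎

The last lemma compares the two ways of counting.

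**Lemma 7.2.** *Let $B$ be a masa in a separable II$_1$ factor $M$. If two distinct subfactors counted by $m(B)$ are unitarily conjugate, then $m(B)=2^{\aleph_0}$.*

*Proof.* Call them $P$ and $\tilde P=wPw^*$, and let $b\in B$ be a projection. The projections $b$ and $w^*bw$ are unitarily equivalent in $P$. So there is a unitary $w_b$ commuting with $b$ such that $w_bPw_b^*=\tilde P$. Conjugating $P$ by $w_bb+1-b$ gives a maximal amenable subfactor $P_b\supset B$ with
$$bP_bb=b\tilde Pb,\qquad(1-b)P_b(1-b)=(1-b)P(1-b).$$

Suppose there is a nonzero projection $d\in B$ such that $bPb\ne b\tilde Pb$ for all nonzero projections $b\in Bd$. Then the $P_b$ with $b\le d$ are pairwise distinct. This gives continuum many extensions, and separability allows no more.

Otherwise there is a partition of unity $(b_n)$ in $B$ with $b_nPb_n=b_n\tilde Pb_n$. Let $v\in b_nPb_m$ be a nonzero partial isometry, and put $e=v^*v$. Choose $\tilde v\in\tilde P$ with the same initial and final projections. The unitary $\tilde v^*v\in eMe$ normalizes $ePe=e\tilde Pe$, so it lies in this algebra by (F1) and (S3). Thus $v\in\tilde P$. Polar decomposition now gives $P\subset\tilde P$, hence $P=\tilde P$, a contradiction. ∎

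**Proof of Theorem D(2).** If $B\not\prec_MA$, part (1) gives $\bar m(B)\le2\le k$.

Otherwise take $v$ as in (S2), and put $a=vv^*$. Let $P$ be a subfactor counted by $m(B)$. Then $vPv^*$ is an amenable subfactor of $aMa$ containing $Aa$. By Theorem A, it lies in some $aN_ia$, and by (F1) it equals $aN_ia$. By (F2), $P$ is conjugate to $N_i$. So again $\bar m(B)\le k$.

By Lemma 7.2, either $m(B)=\bar m(B)$ or $m(B)=2^{\aleph_0}$. Since $m(A)=k$ by Corollary 3.3, we obtain $\bar m(A)=k$. ∎
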